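\documentclass[12pt]{article}
\usepackage[top=27mm, bottom=27mm, left=22mm, right=22mm]{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\renewcommand{\Pr}{\mathop{\mathrm{Pr}}\nolimits}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\VC}{VC}

\title{Thresholds for disjoint members in set systems\\ of bounded VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\F$ be a family of nonempty sets with VC dimension at most $d$ and expectation threshold $q(\F)$. Shangguan showed that a binomial random set of density $Cq(\F)\log((d+1)/\varepsilon)$ contains a member of $\F$ with probability at least $1-\varepsilon$. We prove that density $Cq(\F)\bigl(r+\log((d+1)/\varepsilon)\bigr)$ gives $r$ pairwise disjoint members with the same probability, provided that $q(\F)\le1/\log^2(d+1)$. This bound is optimal up to the constant. The usual coloring argument needs density of order $q(\F)\,r\log(d+1)$.

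We prove the same statement for spread measures. It follows that every $n$-uniform family of VC dimension at most $d$ with more than $\bigl(C(r+\log^2(d+1))\bigr)^n$ members contains an $r$-sunflower. In particular, for arbitrary $n$-uniform families, $(Cr)^n$ members suffice whenever $r\ge\log^2n$. In this range the factor $\log n$ in the bound of Bell, Chueluecha and Warnke is removed, and the base is optimal up to a constant.
\end{abstract}

\section{Introduction}

Once a random set is dense enough to contain a member of a given set system, one can ask how many pairwise disjoint members it contains. We first fix notation and review what is known for a single member. Logarithms are natural unless a base is shown.

For a finite set $U$, let $\Bin(U,p)$ be the law of the random subset that keeps each point independently with probability $p$. Fix a nonempty family $\F\subseteq2^U\setminus\{\varnothing\}$. A \emph{cover} of $\F$ is a family $\G$ such that each member of $\F$ contains a member of $\G$. The \emph{expectation threshold} $q(\F)$ is the largest $p$ for which $\sum_{T\in\G}p^{|T|}\le1/2$ for some cover $\G$. The \emph{fractional expectation threshold} $q_f(\F)$ is the largest $p$ for which $\sum_T\lambda(T)p^{|T|}\le1/2$ for some weights $\lambda\ge0$ with $\sum_{T\subseteq S}\lambda(T)\ge1$ for all $S\in\F$. The \emph{VC dimension} $\VC(\F)$ is the maximum size of a set $D$ with $\{S\cap D:S\in\F\}=2^D$. If $\F$ is \emph{$\ell$-bounded}, meaning that its members have size at most $\ell$, then $\VC(\F)\le\ell$.

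Kahn and Kalai~\cite{KK} conjectured that, for $\ell$-bounded $\F$, a random set of density $Cq(\F)\log(\ell+1)$ is likely to contain a member. Frankston, Kahn, Narayanan and Park~\cite{FKNP} proved this with $q_f$ in place of $q$, Park and Pham~\cite{PP} proved the full conjecture, and Bell~\cite{Bell} found the optimal dependence on the error probability. Talagrand's conjecture~\cite{Talagrand} that $q_f\le Cq$ has recently been proved by OpenAI~\cite{OpenAI}.

Balogh, Bernshteyn, Delcourt, Ferber and Pham~\cite{BBDFP} showed that most of the dependence on $\ell$ can be replaced by dependence on the VC dimension, and Shangguan removed the rest. His main theorem~\cite[Theorem~1.1]{Shangguan} says that if $\VC(\F)\le d$, then density $Cq(\F)\log((d+1)/\varepsilon)$ gives a member with probability at least $1-\varepsilon$.

The standard way to obtain $r$ disjoint members is to split the random set into about $r$ color classes and find one member in each~\cite{ALWZ,BCW,Shangguan}. This needs density of order $q(\F)\,r\log(d+1)$, and to our knowledge no better general bound was known. The argument cannot do better, because a single class may need density $q(\F)\log(d+1)$.

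\subsection{Main results}

\paragraph{Disjoint members versus expectation thresholds.}
Our main theorem shows that the logarithm has to be paid only once.

\begin{theorem}\label{thm:main}
The following holds for some absolute constant $C$. Let $d,r\ge1$ be integers, let $0<\varepsilon\le1/2$, and let $\F\subseteq2^U\setminus\{\varnothing\}$ be nonempty with $\VC(\F)\le d$. If $r\ge2$, assume that $q(\F)\le1/\log^2(d+1)$. If
\begin{equation*}
Cq(\F)\left(r+\log\frac{d+1}{\varepsilon}\right)\le p\le1,
\end{equation*}
then $W\sim\Bin(U,p)$ contains $r$ pairwise disjoint members of $\F$ with probability at least $1-\varepsilon$.
\end{theorem}

The case $r=1$ is Shangguan's theorem. Under the assumption on $q(\F)$, a constant multiple of his density already gives $\log((d+1)/\varepsilon)$ disjoint members, and every larger density $p$ gives $\Omega(p/q(\F))$ of them. To our knowledge this is new even for $d$-bounded families, where it strengthens the theorems of Park--Pham and Bell in the same way.

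\paragraph{The spread version.}
For $k\ge1$, a random set $S\subseteq U$, or its law, is \emph{$k$-spread} if $\Pr[T\subseteq S]\le k^{-|T|}$ for all $T\subseteq U$. We deduce Theorem~\ref{thm:main} from the next statement, which strengthens~\cite[Theorem~1.3]{Shangguan} in the range it covers.

\begin{theorem}\label{thm:spread}
For each $B\ge1$ there is a constant $C=C(B)$ such that the following holds. Let $d,r\ge1$ be integers and let $0<\varepsilon\le1/2$. Let $\mu$ be a $k$-spread probability measure whose support $\F\subseteq2^U\setminus\{\varnothing\}$ satisfies $\VC(\F)\le d$, and assume that $\log^2(d+1)\le Bk$. If
\begin{equation*}
\frac Ck\left(r+\log\frac{d+1}{\varepsilon}\right)\le p\le1,
\end{equation*}
then $W\sim\Bin(U,p)$ contains $r$ pairwise disjoint members of $\F$ with probability at least $1-\varepsilon$.
\end{theorem}

\paragraph{Covering adaptively chosen sets.}
The additive form of these bounds comes from a coupling theorem. Call a random sequence $(S_1,\ldots,S_r)$ of subsets of $U$ \emph{sequentially $k$-spread} if each $S_i$ is $k$-spread conditionally on every possible value of $(S_1,\ldots,S_{i-1})$.

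\begin{theorem}\label{thm:cover}
Let $(S_1,\ldots,S_r)$ be sequentially $k$-spread, with $\E|S_i|\le\ell$ for all $i$, where $\ell\ge1$. Let $0<\varepsilon\le1/2$ and
\begin{equation*}
\frac{40}{k}\left(r+\log\frac{\ell}{\varepsilon}\right)\le p\le1.
\end{equation*}
Then the sequence can be coupled with $W\sim\Bin(U,p)$ so that $\Pr[S_1\cup\cdots\cup S_r\subseteq W]\ge1-\varepsilon$.
\end{theorem}

For $r=1$ this is a coupling form of the spread lemma~\cite{ALWZ,FKNP,Bell}. Applying that case to each set in turn would cost a density of order $r\log(\ell/\varepsilon)/k$. Other recent couplings avoid the logarithm by changing the conclusion. Li~\cite{Li} covers one spread set by two dependent binomial sets, and Fang and Wang~\cite{FW} cover a random thinning of it by one binomial set. We use neither result.

To prove Theorem~\ref{thm:spread}, we choose members one at a time, each from a spread measure on the members that avoid the earlier choices. Theorem~\ref{thm:cover} places their union inside a sparse binomial set. A hypercontractive estimate then shows that deleting such a set leaves a spread family (Proposition~\ref{prop:deletion}), so the process does not get stuck.

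\paragraph{Sharpness and limitations.}
The family of transversals of $d$ equal blocks shows that the densities in Theorems~\ref{thm:main} and~\ref{thm:spread} are optimal up to constants, simultaneously in $r$, $d$ and $\varepsilon$; see Section~\ref{sec:disjoint}.

We do not know whether the assumption $q(\F)\le1/\log^2(d+1)$ can be dropped. Its only real use is in Proposition~\ref{prop:deletion}. It follows from the other hypotheses when $r\ge\log^2(d+1)$, and even the one-member theorem is vacuous when $q(\F)\ge1/(C\log(d+1))$. So the range left open is $1/\log^2(d+1)<q(\F)<1/(C\log(d+1))$.

\subsection{Applications}

\paragraph{Sunflowers.}
An \emph{$r$-sunflower} consists of $r$ distinct sets whose pairwise intersections all coincide. Erd\H{o}s and Rado~\cite{ER} conjectured that every $n$-uniform family with more than $C_r^n$ members contains one. The conjecture is often stated with $C_r=Cr$. Following work of Alweiss, Lovett, Wu and Zhang~\cite{ALWZ} and of Rao~\cite{Rao}, the best general bound is $(Cr\log n)^n$, due to Bell, Chueluecha and Warnke~\cite{BCW}. For fixed $n$ and $r\to\infty$, Kostochka, R\"odl and Talysheva~\cite{KRT} showed that the extremal size is $(1+o(1))r^n$.

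The problem for VC dimension at most $d$ was introduced by Fox, Pach and Suk~\cite{FPS}. After the bound of~\cite{BBDFP}, Ge, Wang, Xu and Zhao~\cite{GWXZ} obtained $(50dr)^n$, and Shangguan~\cite{Shangguan} obtained $(Cr\log(d+1))^n$. We separate the two parameters.

\begin{corollary}\label{cor:sunflower}
The following holds for some absolute constant $C$. For integers $d,n\ge1$ and $r\ge2$, an $n$-uniform family $\F$ with $\VC(\F)\le d$ contains an $r$-sunflower whenever
\begin{equation*}
|\F|>\Bigl(C\bigl(r+\log^2(d+1)\bigr)\Bigr)^n.
\end{equation*}
In particular, if $r\ge\log^2n$, then every $n$-uniform family with more than $(4Cr)^n$ members contains an $r$-sunflower.
\end{corollary}

This improves the base in~\cite{Shangguan} by an unbounded factor when $d\to\infty$ and $r/\log d\to\infty$. It improves the base in~\cite{BCW} likewise when $n\to\infty$ and $r/\log n\to\infty$. For $r\ge\log^2(d+1)$ the base is optimal up to a constant. The corollary gives nothing new for fixed $r$.

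\paragraph{Edge-disjoint copies.}
For spanning structures in random graphs and hypergraphs on $m$ vertices, $q(\F)$ is typically a negative power of $m$ and $\log(d+1)=O(\log m)$. The assumption in Theorem~\ref{thm:main} then holds with much room to spare. For example, fix $s\ge2$ and let $s$ divide $m$. A uniformly random perfect matching of the complete $s$-uniform hypergraph on $m$ vertices is $\Omega_s(m^{s-1})$-spread; see~\cite{FKNP}. By Theorem~\ref{thm:spread}, for $p\ge C_s\log m/m^{s-1}$ the binomial random $s$-uniform hypergraph has $\Omega_s(pm^{s-1})$ edge-disjoint perfect matchings with high probability. This is a constant fraction of its average degree, and it holds from a constant multiple of the threshold onwards.

\paragraph{Organization of the paper.}
Section~\ref{sec:cover} proves Theorem~\ref{thm:cover} by an entropy argument. Section~\ref{sec:deletion} shows that spreadness survives a random deletion. Section~\ref{sec:disjoint} combines the two to prove Theorems~\ref{thm:spread} and~\ref{thm:main}, and gives the sharpness example. Section~\ref{sec:sunflowers} treats sunflowers.

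\section{Covering a sequence of spread sets}\label{sec:cover}

We prove Theorem~\ref{thm:cover} in rounds, each of which exposes one binomial set of density $30/k$ and uses it for all $r$ sets in turn. Using the exposed set for $S_i$ biases its law, and we measure the bias by relative entropy. Apart from a term proportional to $\E|S_i|$, the bias at most doubles at each use. As a result, a geometrically weighted sum of the uncovered sizes drops by a factor of $8$ in each round.

The resampling step comes from the proof of the spread lemma by Mossel, Niles-Weed, Sun and Zadik~\cite{MNSZ}. Coding and entropy proofs of that lemma are due to Rao~\cite{Rao} and Tao~\cite{Tao}. What is new here is that we keep track of the exposed set after it has been used, so that it can be used again.

Throughout this section, $k>30$ and $\rho=30/k$. We write $H$ for entropy and $I$ for mutual information. For a random set $V\subseteq U$, let $D(V)\ge0$ be the relative entropy of its law with respect to $\Bin(U,\rho)$. For a random variable $\xi$, let $D(V\mid\xi)$ be the same quantity for the conditional law of $V$, averaged over $\xi$. Thus
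\begin{equation}\label{eq:conditional}
D(V\mid\xi)=D(V)+I(V;\xi).
\end{equation}
For a fixed $E\subseteq U$, let $V^E$ be obtained from $V$ by replacing $V\cap E$ with an independent sample of $\Bin(E,\rho)$. Then $D(V^E)$ is the relative entropy of $V\setminus E$ with respect to $\Bin(U\setminus E,\rho)$, and hence
\begin{equation}\label{eq:redraw}
D(V^E)\le D(V),\qquad D(V\cup E)=D(V^E)+|E|\log(1/\rho).
\end{equation}

\subsection{Resampling one set}

\begin{lemma}\label{lem:one}
Let $S$ be a $k$-spread random set, and let $V$ be any random set independent of $S$. Using additional randomness, one can define random sets $F$ and $V^+$ such that $F$ has the same law as $S$, $F\subseteq S\cup V$, $V^+\subseteq V$, and
\begin{equation}\label{eq:one}
D(V^+\mid S,F)+2\E|S\cap F|\le2D(V)+\tfrac14\E|S|.
\end{equation}
\end{lemma}

\begin{proof}
Put $Z=S\cup V$. Given $(S,V)$, draw $F$ from the conditional law of $S$ given $Z$. Then $(F,Z)$ has the same law as $(S,Z)$, and in particular $F\subseteq Z$. Moreover, $F$ is conditionally independent of $(S,V)$ given $Z$. Let $V^+=V^{F\setminus S}$. Since $F\setminus S\subseteq V$, we have $V^+\subseteq V$.

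Apply \eqref{eq:redraw} conditionally on $(S,F)$ with $E=F\setminus S$, noting that $V\cup E=V$. Together with \eqref{eq:conditional}, this gives
\begin{equation*}
D(V^+\mid S,F)=D(V)+I(V;S,F)-\E|F\setminus S|\log(1/\rho).
\end{equation*}
As $V$ and $S$ are independent,
\begin{equation*}
I(V;S,F)=H(F\mid S)-H(F\mid S,V)=H(F\mid S)-H(F\mid Z)=I(S;Z)-I(S;F).
\end{equation*}
By \eqref{eq:conditional}, and by \eqref{eq:redraw} applied conditionally on $S$,
\begin{equation*}
I(S;Z)\le D(Z\mid S)\le D(V)+\E|S|\log(1/\rho).
\end{equation*}
Since $\E|S|=\E|F|=\E|F\setminus S|+\E|S\cap F|$, the last three displays yield
\begin{equation}\label{eq:balance}
D(V^+\mid S,F)\le2D(V)+\E|S\cap F|\log(1/\rho)-I(S;F).
\end{equation}

It remains to bound $I(S;F)$ from below. Let $b=e^2/\rho$. For each fixed $E\subseteq U$, spreadness gives
\begin{equation*}
\E\,b^{|S\cap E|}=\sum_{T\subseteq E}(b-1)^{|T|}\Pr[T\subseteq S]\le(1+b/k)^{|E|}\le e^{|E|/4},
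\end{equation*}
because $b/k=e^2/30<1/4$. By the Gibbs variational inequality, the relative entropy of the law of $S$ given $F=E$, with respect to the law of $S$, is at least
\begin{equation*}
\E\bigl[\,|S\cap E|\bigm|F=E\,\bigr]\log b-|E|/4.
\end{equation*}
Averaging over $F$ gives $I(S;F)\ge\E|S\cap F|\,(2+\log(1/\rho))-\E|S|/4$. Substituting this into \eqref{eq:balance} proves \eqref{eq:one}.
\end{proof}

\subsection{Resampling a sequence}

For a random sequence $\mathbf S=(S_1,\ldots,S_r)$, define its \emph{weight} by $w(\mathbf S)=\sum_{i=1}^r2^{-i}\E|S_i|$. The next lemma describes one round.

\begin{lemma}\label{lem:round}
Let $\mathbf S=(S_1,\ldots,S_r)$ be sequentially $k$-spread. There are jointly distributed $V$, $\mathbf F=(F_1,\ldots,F_r)$ and $\mathbf M=(M_1,\ldots,M_r)$ such that:
\begin{enumerate}
\item[(a)] $V\sim\Bin(U,\rho)$, and $\mathbf F$ has the same law as $\mathbf S$;
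\item[(b)] $F_i\subseteq V\cup M_i$ for every $i$;
\item[(c)] conditionally on any value of $V$, the sequence $\mathbf M$ is sequentially $k$-spread;
\item[(d)] $w(\mathbf M)\le w(\mathbf S)/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
Sample $V_1=V\sim\Bin(U,\rho)$. For $i=1,\ldots,r$ we construct sets $R_i$, $F_i$ and $V_{i+1}$ as follows. Write $\xi_i=(R_1,F_1,\ldots,R_{i-1},F_{i-1})$. Using fresh randomness, draw $R_i$ from the conditional law of $S_i$ given $(S_1,\ldots,S_{i-1})=(F_1,\ldots,F_{i-1})$. Conditionally on $\xi_i$, the set $R_i$ is $k$-spread and independent of $V_i$. Apply Lemma~\ref{lem:one} to $(R_i,V_i)$ under this conditional law, again with fresh randomness, and call the resulting sets $F_i$ and $V_{i+1}$. Finally, put $M_i=R_i\cap F_i$.

Given $\xi_i$, the sets $F_i$ and $R_i$ have the same law. By induction, $(F_1,\ldots,F_i)$ has the law of $(S_1,\ldots,S_i)$. This shows that the construction is well defined, proves (a), and gives $\E|R_i|=\E|S_i|$. Part (b) holds because $F_i\subseteq R_i\cup V_i$ and $V_i\subseteq V$.

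The set $R_i$ is $k$-spread conditionally on $(V,\xi_i)$, and so is its subset $M_i$. The sets $M_1,\ldots,M_{i-1}$ are determined by $\xi_i$, and a mixture of $k$-spread laws is $k$-spread. This proves (c).

For (d), let $\Delta_i=D(V_i\mid\xi_i)$, so that $\Delta_1=0$. Averaging \eqref{eq:one} over $\xi_i$ gives
\begin{equation*}
\Delta_{i+1}+2\E|M_i|\le2\Delta_i+\tfrac14\E|S_i|.
\end{equation*}
Multiply by $2^{-i}$ and sum over $i$. The terms $\Delta_i$ telescope, leaving $2^{-r}\Delta_{r+1}+2w(\mathbf M)\le w(\mathbf S)/4$. Since $\Delta_{r+1}\ge0$, part (d) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
The hypothesis $p\le1$ forces $k>30$. We claim that, for every integer $t\ge0$, every sequentially $k$-spread $\mathbf S$ can be coupled with $W_t\sim\Bin(U,1-(1-\rho)^t)$ so that
\begin{equation}\label{eq:iterate}
\sum_{i=1}^r2^{-i}\E|S_i\setminus W_t|\le8^{-t}w(\mathbf S).
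\end{equation}
This is trivial for $t=0$. For $t\ge1$, take $(V,\mathbf F,\mathbf M)$ from Lemma~\ref{lem:round}. For each value of $V$, the induction hypothesis couples the conditional law of $\mathbf M$ with a set $W_{t-1}$. Sample $W_{t-1}$ given $(V,\mathbf M)$ according to these couplings. Its conditional law given $V$ is always the same binomial law, so it is independent of $V$. Hence $W_t=V\cup W_{t-1}$ has the required law. Since $F_i\setminus W_t\subseteq M_i\setminus W_{t-1}$, averaging over $V$ gives
\begin{equation*}
\sum_{i=1}^r2^{-i}\E|F_i\setminus W_t|\le8^{-(t-1)}w(\mathbf M)\le8^{-t}w(\mathbf S).
\end{equation*}
As $\mathbf F$ has the law of $\mathbf S$, this proves the claim.

Now take $t=\lceil\log_8(2^r\ell/\varepsilon)\rceil$. By \eqref{eq:iterate} and $w(\mathbf S)\le\ell$,
\begin{equation*}
\Pr[S_1\cup\cdots\cup S_r\not\subseteq W_t]\le\sum_{i=1}^r\E|S_i\setminus W_t|\le2^r8^{-t}\ell\le\varepsilon.
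\end{equation*}
The density of $W_t$ is at most $30t/k$, and $30t\le10r+15\log(\ell/\varepsilon)+30\le pk$. Adding independent points to $W_t$ brings its density up to $p$.
\end{proof}

\section{Spread measures after a random deletion}\label{sec:deletion}

We next show that the members of a spread family that avoid a sparse binomial set $X$ still carry a spread measure. Conditioning the original measure on avoiding $X$ can destroy its spreadness, so we proceed differently. We couple a member $S$ with a binomial set $V$ that is likely to contain it, and choose $X$ disjoint from $V$. Since $V$ is sparse, $X$ says little about it. A hypercontractive inequality turns this into high-moment bounds for $\Pr[T\subseteq S\mid X]$, and these are strong enough for a union bound over all $T\subseteq S$.

\subsection{A hypercontractive estimate}

The reduction to a single coordinate in the next proof is the classical tensorization argument; see Bonami~\cite{Bonami} and Ahlswede and G\'acs~\cite{AG}.

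\begin{lemma}\label{lem:hyper}
Let $0<\delta\le1/16$, $p>0$ and $2\le j\le1/(2p)$. Independently for each point of $U$, put it in $V$ with probability $p$, in $X$ with probability $\delta$, and in neither set otherwise. Then every $\phi:2^U\to[0,1]$ satisfies
\begin{equation*}
\E\Bigl[\E[\phi(V)\mid X]^j\Bigr]\le\bigl(\E\phi(V)\bigr)^{j(1-8\delta)}.
\end{equation*}
\end{lemma}

\begin{proof}
Put $s=1/(1-8\delta)$, so that $1<s\le2\le j$, and write $P\phi(X)=\E[\phi(V)\mid X]$. We show that
\begin{equation}\label{eq:hyper}
\|P\phi\|_j\le\|\phi\|_s\qquad\text{for every }\phi\ge0,
\end{equation}
where the norms are taken under the laws of $X$ and $V$, respectively. This suffices, since $\|\phi\|_s\le(\E\phi)^{1/s}$ when $0\le\phi\le1$.

\paragraph{One coordinate.}
Suppose that $|U|=1$, and normalize so that $\E\phi=1$. For some $u\in[0,1]$ we have $\phi(U)=u/p$ and $\phi(\varnothing)=(1-u)/(1-p)$. Put
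\begin{equation*}
v=|u-p|,\qquad y=\frac{u-p}{1-p},\qquad z=\frac{jy}{1-\delta}.
\end{equation*}
With probability $\delta$ the point lies in $X$, and then $P\phi=\phi(\varnothing)=1-y$. Since $\E P\phi=1$, the other value of $P\phi$ is $1+\delta y/(1-\delta)$. Using $1+x\le e^x$, we obtain
\begin{equation*}
\E(P\phi)^j\le\delta e^{-(1-\delta)z}+(1-\delta)e^{\delta z}
=e^{\delta z}\bigl(1+\delta(e^{-z}-1)\bigr)\le\exp\bigl(\delta(e^{-z}-1+z)\bigr).
\end{equation*}
As $p\le1/4$ and $\delta\le1/16$, we have $|z|\le2jv$ and $z\ge-2jp\ge-1$. For $z\ge-1$ one has $e^{-z}-1+z\le\min\{z^2,|z|\}$. Therefore
\begin{equation}\label{eq:upper}
\log\|P\phi\|_j\le\delta\min\{4jv^2,2v\}\le2\delta\min\{v^2/p,v\}.
\end{equation}
On the other hand, let
\begin{equation*}
h(u)=\E[\phi\log\phi]=u\log\frac up+(1-u)\log\frac{1-u}{1-p}.
\end{equation*}
Then $h(p)=h'(p)=0$, and $h''(x)=1/(x(1-x))\ge1/(p+v)$ for $x$ between $p$ and $u$. Hence $h(u)\ge v^2/(2(p+v))\ge\frac14\min\{v^2/p,v\}$. Jensen's inequality for the probability measure with density $\phi$ gives
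\begin{equation*}
\log\|\phi\|_s=\frac1s\log\E[\phi\cdot\phi^{s-1}]\ge\frac{s-1}{s}\,h(u)=8\delta h(u)\ge2\delta\min\{v^2/p,v\}.
\end{equation*}
Together with \eqref{eq:upper}, this proves \eqref{eq:hyper} for one coordinate.

\paragraph{Tensorization.}
For larger $U$, split the coordinates into one point and the rest. Write $X=(X_1,X_2)$, $V=(V_1,V_2)$ and $P=P_1P_2$ accordingly. The one-coordinate case, Minkowski's inequality (valid since $s\le j$) and induction on $|U|$ give, in this order,
\begin{equation*}
\|P\phi\|_j\le\bigl\|\|P_2\phi\|_{L^s(V_1)}\bigr\|_{L^j(X_2)}
\le\bigl\|\|P_2\phi\|_{L^j(X_2)}\bigr\|_{L^s(V_1)}\le\|\phi\|_s.\qedhere
\end{equation*}
\end{proof}

\subsection{Deleting a binomial set}

\begin{proposition}\label{prop:deletion}
For each $B\ge1$ there is a constant $A=A(B)$ such that the following holds. Let $k\ge A$ and $\ell\ge3$ satisfy $\log^2\ell\le Bk$. Let $\nu$ be a $k$-spread probability measure on $2^U$ with $\ell$-bounded support $\mathcal H$, and let $X\sim\Bin(U,\delta)$, where $0<\delta\le1/(8\log k)$. With probability at least $1-4/\ell$, the family $\{S\in\mathcal H:S\cap X=\varnothing\}$ supports a $(k/A)$-spread probability measure.
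\end{proposition}

\begin{proof}
Put $a=\exp(2+1440B)$ and $A=2a$, and set
\begin{equation*}
p=\frac{120\log\ell}{k},\qquad j=\frac1{2p}=\frac{k}{240\log\ell}.
\end{equation*}
The hypotheses give $j\ge\sqrt{k/B}/240\ge2$, $j\ge\log\ell/(240B)$ and $\delta\le1/16$.

By Theorem~\ref{thm:cover} with $r=1$ and $\varepsilon=1/\ell$, we can couple $S\sim\nu$ with $V\sim\Bin(U,p)$ so that $\Pr[S\not\subseteq V]\le1/\ell$. Given $(S,V)$, sample $X\sim\Bin(U\setminus V,\delta/(1-p))$. Then $(V,X)$ has the law in Lemma~\ref{lem:hyper}, and in particular $X\sim\Bin(U,\delta)$. Also, $S$ and $X$ are conditionally independent given $V$.

For a nonempty $T\subseteq U$, put
\begin{equation*}
z_T=\Pr[T\subseteq S],\qquad L_T=\Pr[T\subseteq S\mid X].
\end{equation*}
Apply Lemma~\ref{lem:hyper} to $\phi(V)=\Pr[T\subseteq S\mid V]$. Since $z_T\le k^{-|T|}$ and $j(1-8\delta)\ge1$, we get
\begin{equation*}
\E L_T^j\le z_T^{j(1-8\delta)}\le z_T\,k^{-(j-1-8\delta j)|T|}.
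\end{equation*}
Call $T$ \emph{heavy} if $L_T>(a/k)^{|T|}$. This event is determined by $X$, so
\begin{equation*}
\Pr[T\subseteq S\text{ and $T$ is heavy}]=\E\bigl[L_T\mathbf 1_{\{T\text{ heavy}\}}\bigr]
\le(k/a)^{(j-1)|T|}\,\E L_T^j\le z_T\gamma^{|T|},
\end{equation*}
where $\gamma=k^{8\delta j}a^{1-j}$. Since $k^{8\delta}\le e$ and $j-1\ge j/2$,
\begin{equation*}
\gamma\le(e/\sqrt a)^j=e^{-720Bj}\le\ell^{-3}.
\end{equation*}
Summing over nonempty $T$ shows that $S$ has a heavy subset with probability at most
\begin{equation*}
\sum_{T\ne\varnothing}z_T\gamma^{|T|}=\E(1+\gamma)^{|S|}-1\le e^{\gamma\ell}-1\le1/\ell.
\end{equation*}

Let $\mathcal E$ be the event that $S\subseteq V$ and $S$ has no heavy subset. Then $\Pr[\mathcal E]\ge1-2/\ell$. By Markov's inequality, $\Pr[\mathcal E\mid X]\ge1/2$ with probability at least $1-4/\ell$. Fix such an $X$, and consider the law of $S$ given $X$ and $\mathcal E$. It is supported on members of $\mathcal H$ that avoid $X$, because $V\cap X=\varnothing$. Under this law, a heavy set is never contained in $S$. Any other nonempty $T$ is contained in $S$ with probability at most $2(a/k)^{|T|}\le(A/k)^{|T|}$. So the law is $(k/A)$-spread.
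\end{proof}

\section{The disjoint-members theorems}\label{sec:disjoint}

We first find about $\log(d+1)$ disjoint members at the density needed for one. A preliminary exposure compresses the members to fragments of size polynomial in $d$, and Sections~\ref{sec:cover} and~\ref{sec:deletion} then supply disjoint fragments. Repeating this in disjoint color classes gives Theorem~\ref{thm:spread}, and duality gives Theorem~\ref{thm:main}.

The VC dimension enters only through the following lemma on minimum fragments.

\begin{lemma}[{Shangguan~\cite[Lemma~3.1]{Shangguan}}]\label{lem:fragment}
The following holds for some absolute constant $C_{\mathrm{tr}}$. Let $k\ge34$, and let $\mu$ be a $k$-spread probability measure whose support $\F$ has VC dimension at most $d$, where $d\ge1$. To each $S\in\F$ and $V\subseteq U$ one can assign a set $M(S,V)\subseteq S\setminus V$ so that $V\cup M(S,V)$ contains a member of $\F$ and, for independent $S\sim\mu$ and $V\sim\Bin(U,16/k)$ and every integer $t\ge1$,
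\begin{equation*}
\Pr[|M(S,V)|\ge t]\le\tfrac43(C_{\mathrm{tr}}d)^d4^{-t}.
\end{equation*}
\end{lemma}

If $\F$ is $d$-bounded, one can simply take $M(S,V)=S\setminus V$ below, and Lemma~\ref{lem:fragment} is not needed.

\begin{proposition}\label{prop:base}
For each $B\ge1$ there are constants $C_1$ and $k_0$ such that the following holds. Let $\mu$, $\F$, $k$ and $d$ be as in Theorem~\ref{thm:spread}, suppose that $k\ge k_0$, and put $h=\lceil\log(d+1)\rceil$. Then $C_1h/k\le1$, and a sample of $\Bin(U,C_1h/k)$ contains $h$ pairwise disjoint members of $\F$ with probability at least $1-e^{-h}/4$.
\end{proposition}

\begin{proof}
Fix an absolute integer $C_0$ so large that, for every $d\ge1$, the number $\ell=(d+1)^{C_0}$ satisfies
\begin{equation*}
\tfrac43(C_{\mathrm{tr}}d)^d4^{-\ell}\le1/\ell,\qquad 7h/\ell\le e^{-h}/4.
\end{equation*}
We have $\log^2\ell\le2C_0^2B\cdot(k/2)$. Let $A=A(2C_0^2B)$ be given by Proposition~\ref{prop:deletion}, and put
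\begin{equation*}
k'=\frac{k}{2A},\qquad p_1=\frac{40}{k'}(h+2\log\ell).
\end{equation*}
As $\log\ell\le C_0h$, there is a constant $C_1$, depending only on $B$, with $32h/k+p_1\le C_1h/k$. Since $h\le2\log(d+1)\le2\sqrt{Bk}$, we can choose $k_0\ge\max\{34,2A\}$ so that $C_1h/k\le1/(8\log k)$ whenever $k\ge k_0$.

\paragraph{Compressing the members.}
Color the points of $U$ independently, giving each of the colors $1,\ldots,h$ probability $16/k$ and leaving a point uncolored otherwise. Let $V_1,\ldots,V_h$ be the color classes, and let $Y$ be their union. Call $V_i$ \emph{good} if $\Pr_{S\sim\mu}[|M(S,V_i)|\le\ell]\ge1/2$. By Lemma~\ref{lem:fragment} and Markov's inequality, each $V_i$ is good with probability at least $1-2/\ell$.

For a good $V_i$, let $\nu_i$ be the law of $M(S,V_i)$ conditioned on $|M(S,V_i)|\le\ell$, and let $\mathcal H_i$ be its support. As in~\cite{Shangguan}, this measure is $(k/2)$-spread, because $M(S,V_i)\subseteq S$ and the conditioning event has probability at least $1/2$. The family $\mathcal H_i$ is $\ell$-bounded, lives on $U\setminus V_i$, and depends only on $V_i$.

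Say that $X\subseteq U$ \emph{blocks $i$} if the members of $\mathcal H_i$ avoiding $X$ support no $k'$-spread probability measure. This property is increasing in $X$ and, for a given $V_i$, depends only on $X\setminus V_i$.

\paragraph{Choosing disjoint fragments.}
Condition on the coloring. If some class is not good, put $M_1=\cdots=M_h=\varnothing$. Otherwise, define $M_1,\ldots,M_h$ in order. If $X_i=Y\cup M_1\cup\cdots\cup M_{i-1}$ blocks $i$, put $M_i=\varnothing$. If it does not, draw $M_i$ from a $k'$-spread measure on the members of $\mathcal H_i$ that avoid $X_i$.

In every case, $(M_1,\ldots,M_h)$ is sequentially $k'$-spread given the coloring, and $|M_i|\le\ell$. Apply Theorem~\ref{thm:cover} with $\varepsilon=1/\ell$, separately for each coloring. This gives a set $W\sim\Bin(U,p_1)$, independent of the coloring, such that
\begin{equation*}
\Pr[M_1\cup\cdots\cup M_h\not\subseteq W]\le1/\ell.
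\end{equation*}

\paragraph{No step is blocked.}
Fix $i$ and condition on a good value of $V_i$ alone. Since $W$ is independent of the coloring, $(Y\cup W)\setminus V_i$ is a binomial subset of $U\setminus V_i$ of density at most
\begin{equation*}
\frac{16(h-1)/k}{1-16/k}+p_1\le\frac{32h}{k}+p_1\le\frac1{8\log k}.
\end{equation*}
Proposition~\ref{prop:deletion}, applied to $\nu_i$ on the ground set $U\setminus V_i$ with spread parameter $k/2$, shows that $Y\cup W$ blocks $i$ with probability at most $4/\ell$.

So, except with probability at most $2h/\ell+1/\ell+4h/\ell\le e^{-h}/4$, all classes are good, $W$ contains every $M_i$, and $Y\cup W$ blocks no $i$. On this event $X_i\subseteq Y\cup W$ for every $i$, so $X_i$ does not block $i$. Hence $M_i\in\mathcal H_i$ and $M_i\cap X_i=\varnothing$. The sets $V_i\cup M_i$ are therefore pairwise disjoint subsets of $Y\cup W$, and each contains a member of $\F$. Finally, $Y\cup W$ is binomial with density at most $16h/k+p_1\le C_1h/k$, and the event in question is increasing.
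\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
Take $C=\max\{2C_1,k_0\}$, with $C_1$ and $k_0$ from Proposition~\ref{prop:base}. Since $p\le1$, we have $k\ge k_0$. Put
\begin{equation*}
h=\lceil\log(d+1)\rceil,\qquad N=\left\lceil\frac{2(r+\log(1/\varepsilon))}{h}\right\rceil.
\end{equation*}
Then $Nh\le2(r+\log((d+1)/\varepsilon))$, so $NC_1h/k\le p$. By coloring the points of $W$ independently, we can find disjoint subsets $W_1,\ldots,W_N$ of $W$, each with law $\Bin(U,C_1h/k)$.

Say that $W_i$ \emph{fails} if it does not contain $h$ pairwise disjoint members of $\F$. This is a decreasing event, and it has probability at most $e^{-h}/4$. The indicators $\mathbf 1_{\{x\in W_i\}}$ are negatively associated, as in every balls-and-bins experiment~\cite{DR}. Hence, for each $J\subseteq\{1,\ldots,N\}$, the probability that all $W_i$ with $i\in J$ fail is at most $(e^{-h}/4)^{|J|}$. The probability that at least $N/2$ classes fail is thus at most
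\begin{equation*}
2^N(e^{-h}/4)^{N/2}=e^{-hN/2}\le\varepsilon.
\end{equation*}
Otherwise $W$ contains at least $hN/2\ge r$ pairwise disjoint members.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $r=1$ is~\cite[Theorem~1.1]{Shangguan}, so let $r\ge2$. We use two known facts. First, there is an absolute constant $C_2\ge1$ with $q_f(\F)\le C_2q(\F)$~\cite{OpenAI}. Second, by Talagrand's duality argument (see~\cite[Proposition~1.5]{FKNP}), if $q_f(\F)\le1/2$, then $\F$ supports a $(2q_f(\F))^{-1}$-spread probability measure.

Put $k=(2C_2q(\F))^{-1}$. If $C\ge2C_2$, then $p\le1$ gives $k\ge1$, and the two facts provide a $k$-spread measure supported on a subfamily of $\F$. This subfamily has VC dimension at most $d$, and $\log^2(d+1)\le1/q(\F)=2C_2k$. Theorem~\ref{thm:spread} with $B=2C_2$ now gives the result, once $C$ is at least $2C_2$ times the constant of that theorem.
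\end{proof}

This is our only use of~\cite{OpenAI}. Without it, the same proof gives Theorem~\ref{thm:main} with $q_f(\F)$ in place of $q(\F)$.

\paragraph{The transversal example.}
We use the standard example from~\cite{ALWZ,BCW,Shangguan}. Let $U$ consist of $d$ disjoint blocks of size $L\ge\max\{2,\log^2(d+1)\}$, and let $\F$ be the family of sets with exactly one point in each block. Then $\VC(\F)=d$, the uniform measure on $\F$ is $L$-spread, and $q(\F)\le1/L$. So the hypotheses of both theorems hold.

Suppose that $p\le1/2$ and that $\Bin(U,p)$ contains $r$ disjoint members with probability at least $1-\varepsilon$. The first block must receive at least $r$ points, so Markov's inequality gives $pL\ge r/2$. Every block must be hit, so $(1-(1-p)^L)^d\ge1-\varepsilon$. This implies
\begin{equation*}
de^{-2pL}\le d(1-p)^L\le\log\frac1{1-\varepsilon}\le2\varepsilon,
\end{equation*}
and hence $\log((d+1)/\varepsilon)\le2pL+\log4$. Combining the two bounds gives
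\begin{equation*}
p\ge\frac1{8L}\left(r+\log\frac{d+1}{\varepsilon}\right),
\end{equation*}
which matches Theorems~\ref{thm:main} and~\ref{thm:spread} up to a constant factor.

\section{Sunflowers}\label{sec:sunflowers}

A large uniform family has a link on which the uniform measure is spread, by the usual maximal-core argument~\cite{ALWZ}. Theorem~\ref{thm:spread} with $p=1$ then provides the petals directly.

\begin{proof}[Proof of Corollary~\ref{cor:sunflower}]
Let $C'\ge1$ be a constant for Theorem~\ref{thm:spread} with $B=1$, and put $k=2C'(r+\log^2(d+1))$. Suppose that $|\F|>k^n$. For $T\subseteq U$, write $\F_T=\{S\setminus T:S\in\F,\ T\subseteq S\}$. Choose $T$ maximal subject to $|\F_T|\ge|\F|k^{-|T|}$; the empty set satisfies this condition.

We have $|T|<n$, since otherwise $|\F_T|\le1$ for $|T|=n$ and $\F_T=\varnothing$ for $|T|>n$, and neither is compatible with $|\F|>k^n$. Thus the members of $\F_T$ are nonempty. By maximality, every nonempty $E\subseteq U\setminus T$ satisfies
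\begin{equation*}
|\F_{T\cup E}|<|\F|k^{-|T|-|E|}\le|\F_T|k^{-|E|}.
\end{equation*}
So the uniform measure on $\F_T$ is $k$-spread. Also $\VC(\F_T)\le d$ and $\log^2(d+1)\le k$.

Since $r\ge2$, we have $r+\log(2(d+1))\le2(r+\log^2(d+1))$. Hence Theorem~\ref{thm:spread} applies to $\F_T$ with $p=1$ and $\varepsilon=1/2$, and $\F_T$ has $r$ pairwise disjoint members. Their unions with $T$ form an $r$-sunflower in $\F$. This proves the first assertion with $C=2C'$.

For the second, take $d=n$. If $r\ge\log^2n$, then $\log^2(n+1)\le2\log^2n+1\le3r$.
\end{proof}

A base linear in $r$ is necessary even for VC dimension one. Consider the root-to-leaf paths, viewed as edge sets, in the complete $(r-1)$-ary tree of depth $n$. They form an $n$-uniform family of size $(r-1)^n$ and VC dimension at most one. The family has no $r$-sunflower, because the petals would have to leave the common initial path along $r$ different edges.

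\end{document}
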